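\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\KW}{\mathsf{KW}}
\newcommand{\CC}{\mathsf{CC}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\Lf}{\mathsf{L}}
\newcommand{\C}{\mathsf{C}}
\newcommand{\mC}{\mathsf{mC}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\DeclareMathOperator{\cond}{cond}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\score}{score}
\DeclareMathOperator{\depth}{depth}

\title{Toward Better Depth Lower Bounds:\\ Strong and Monotone Composition of Arbitrary Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Karchmer--Raz--Wigderson (KRW) conjecture predicts that formula depth is nearly additive under composition, and it implies $\mathsf{P}\not\subseteq\mathsf{NC}^1$. It is open even for strong composition and for monotone formulas. For strong composition with an outer function of $m$ variables, the best general bound, due to Meir, loses about $0.96m$ and holds for some inner function.

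We prove that, for \emph{all} non-constant functions $f$ and $g$ of $m$ and $n$ variables,
\[
\CC(\KW_f\circledast\KW_g)\ \ge\ \D(f)+\D(g)-o(m)-O(\log n).
\]
We prove the same inequality for the standard composition of monotone formulas. We also show that every $f$ has hard inner functions, described by $2^{\ell}$-bit truth tables, for which strong composition loses only $O(\sqrt{\D(f)\log m}+\log(m\ell))$. All three results hold for the logarithm of size as well. Either bound on strong composition, if extended to standard composition, would separate $\mathsf{P}$ from $\mathsf{NC}^1$; we do not obtain this extension.

The proof treats the top of a formula as an electrical network. We show that its conductance barely drops when one row of the input is switched from a one of $g$ to a zero of $g$. Switching all rows lets us replace every bottom subformula by a small DNF, which leaves a formula for $f$.
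\end{abstract}

\section{Introduction}

No explicit function is known to require de Morgan formulas of depth $(3+\varepsilon)\log n$: H{\aa}stad's bound~\cite{Has98} has been improved only in lower order terms~\cite{Tal14}. Karchmer, Raz, and Wigderson~\cite{KRW95} proposed to go further by means of composition. Given $f\colon\{0,1\}^m\to\{0,1\}$ and $g\colon\{0,1\}^n\to\{0,1\}$, the function $f\diamond g$ maps an $m\times n$ matrix with rows $X_1,\dots,X_m$ to $f(g(X_1),\dots,g(X_m))$. Its formula depth satisfies $\D(f\diamond g)\le\D(f)+\D(g)$. The KRW conjecture says that this is nearly an equality, and it implies $\mathsf{P}\not\subseteq\mathsf{NC}^1$.

The conjecture is usually studied through communication games. In the game $\KW_f$, Alice holds a one of $f$, Bob holds a zero of $f$, and they look for a coordinate where their inputs differ. Its communication complexity $\CC(\KW_f)$ equals $\D(f)$~\cite{KW90}. The conjecture is known when $g$ is parity~\cite{Has98,DM18} and, more generally, when a variant of the quantum adversary bound is tight for $g$~\cite{FMT}. Analogues are known when the inner game, the outer game, or both are replaced by the universal relation~\cite{EIRS01,GMWW17,MS21,Wu23,CKMS26}.

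Two other versions keep both functions. In the \emph{strong composition} $\KW_f\circledast\KW_g$, Alice holds $X\in(f\diamond g)^{-1}(1)$, Bob holds $Y\in(f\diamond g)^{-1}(0)$, and an answer is a pair $(i,j)$ with $X_{i,j}\ne Y_{i,j}$ \emph{and} $g(X_i)\ne g(Y_i)$. The obvious protocol meets the extra requirement, so any proof of the KRW conjecture has to handle this game. The \emph{monotone} KRW conjecture concerns standard composition of monotone formulas. De Rezende et al.~\cite{RMNPR24} proved it for inner functions whose hardness comes from a lifting theorem.

The best general bound for strong composition is the following. Here $\Lf(f)$ is the formula size of $f$.

\begin{theorem}[Meir~\cite{Meir25}]\label{thm:meir}
For some constant $\gamma>0.04$, every non-constant $f\colon\{0,1\}^m\to\{0,1\}$ and every $n$ admit a function $g\colon\{0,1\}^n\to\{0,1\}$ with
\[
\CC(\KW_f\circledast\KW_g)\ge\log\Lf(f)+n-(1-\gamma)m-O(\log(mn)).
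\]
\end{theorem}

Thus, at most about four percent of the hardness of $f$ is known to survive. Meir also identified a barrier to reaching $\gamma=0.64$ by his method. Chukhin, Kulikov, and Mihajlin~\cite{CKM25} obtained an asymptotically tight bound when the outer function is parity and the inner function is random.

\subsection{Our Results}

We replace the constant $\gamma$ by $1-o(1)$, and we do so for every inner function. For a random outer function, this determines the complexity of the game asymptotically.

\begin{corollary}\label{cor:random}
With probability $1-o(1)$, a random $f\colon\{0,1\}^m\to\{0,1\}$ satisfies, for all $n$ and all non-constant $g\colon\{0,1\}^n\to\{0,1\}$,
\[
\CC(\KW_f\circledast\KW_g)\ge(1-o(1))m+\D(g)-O(\log n).
\]
\end{corollary}

For two random functions of $m$ variables, the complexity is therefore $(2-o(1))m$. The corollary follows from the next theorem, because $\D(f)\ge m-O(\log m)$ for almost all $f$ by counting.

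Throughout, $\C$ denotes either the depth or the logarithm of the number of leaves; \emph{every statement holds for both choices}. For a function or a game, $\C$ is minimized over formulas or protocols, and $\mC$ is minimized over monotone formulas.

\begin{theorem}\label{thm:strong}
For $m\ge4$ and all non-constant $f\colon\{0,1\}^m\to\{0,1\}$ and $g\colon\{0,1\}^n\to\{0,1\}$,
\[
\C(\KW_f\circledast\KW_g)\ge\C(f)+\C(g)-O\Big(\frac{m\log\log m}{\log m}+\log n\Big).
\]
\end{theorem}

For monotone formulas, we get the same bound for standard composition. It proves the monotone KRW conjecture, up to lower order terms, for every inner function and every outer function with $\mC(f)=\Omega(m)$. Almost all monotone functions $f$ have this property.

\begin{theorem}\label{thm:monotone}
For $m\ge4$ and all non-constant monotone $f\colon\{0,1\}^m\to\{0,1\}$ and $g\colon\{0,1\}^n\to\{0,1\}$,
\[
\mC(f\diamond g)\ge\mC(f)+\mC(g)-O\Big(\frac{m\log\log m}{\log m}+\log n\Big).
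\]
\end{theorem}

These bounds are informative only when $f$ is hard in terms of $m$. If we may choose the inner function, the loss becomes $o(\C(f))+O(\log\ell)$ as soon as $\C(f)=\omega(\log m)$, where $\ell$ is the hardness we ask of the inner function.

\begin{theorem}\label{thm:outer}
Let $f\colon\{0,1\}^m\to\{0,1\}$ be non-constant, $m\ge2$, and $r=\lceil\sqrt{\C(f)\log m}+\log m\rceil$. For every $\ell$ above an absolute constant, there are $k=2^{O(r)}$ functions $g_1,\dots,g_k\colon\{0,1\}^\ell\to\{0,1\}$ such that $g(x_1,\dots,x_k)=g_1(x_1)\oplus\dots\oplus g_k(x_k)$ satisfies $\C(g)\ge\ell-O(\log\ell)$ and
\[
\C(\KW_f\circledast\KW_g)\ge\C(f)+\C(g)-O(r+\log\ell).
\]
\end{theorem}

Unlike Theorem~\ref{thm:meir}, each of Theorems~\ref{thm:strong} and~\ref{thm:outer} is strong enough for the argument of~\cite{KRW95}. Suppose that one of them held for $\diamond$ in place of $\circledast$, and fix a constant $j$. Composing $j$ functions would give depth $(j-o(1))\ell$ for a function described by $2^{\ell+o(\ell)}$ bits. (With Theorem~\ref{thm:strong}, one adds random outer functions of $\ell$ variables. With Theorem~\ref{thm:outer}, one adds inner functions, and $\log m=o(\ell)$ at every step.) Making the description part of the input would then give $\mathsf{P}\not\subseteq\mathsf{NC}^1$.

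Our proof uses the strong requirement in an essential way and gives no new lower bound for general de Morgan formulas. It also leaves open whether the loss can be made polylogarithmic. In particular, it does not subsume the bound of~\cite{CKM25}, where the outer function has logarithmic depth.

Earlier proofs for strong composition follow a protocol until the outer game is almost solved, and then extract a hard instance of the inner game. We instead transform the whole formula, using effective conductance as a potential function. Several ingredients have known sources. Jeffery and Kimmel~\cite{JK17} used the conductance of a formula in quantum algorithms. Fischer, Goldhirsh, and Lachish~\cite{FGL16} showed that the distance to satisfying a read-once formula can be estimated from few leaves, which suggested our notion of stability. Hard distributions obtained by minimax go back to Impagliazzo and Nisan~\cite{Imp95}. Such distributions, and hybrid arguments on protocol trees, were recently used for choice problems and for the universal relation in~\cite{CKMS26}.

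\section{Notation, Known Facts, and Technical Lemmas}

We write $\log$ and $\ln$ for the binary and natural logarithms, and $\B_n$ for the set of Boolean functions of $n$ variables. A string $a\in\{0,1\}^M$ is identified with a subset of $[M]=\{1,\dots,M\}$. For a matrix $X$ and a set $I$ of rows, $X^I$ is the matrix obtained by overwriting the rows in $I$ with ones. For a distribution $\mu$ and a formula $\phi$, we put $\mu(\phi)=\Pr_{x\sim\mu}[\phi(x)=1]$.

\subsection{Boolean Formulas}

Formulas have binary gates $\lor$ and $\land$, and their leaves are literals or constants. A monotone formula has no negated variables. Constants can be eliminated from a formula for a non-constant function without increasing its size or depth. Substituting formulas of complexity at most $h$ for the leaves increases $\C$ by at most $h$. Expanding on one variable at a time shows that $\C(f)\le2m$ for $f\in\B_m$, and that $\mC(f)\le 2m$ if $f$ is monotone.

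A \emph{tree} is a monotone formula in which each variable occurs exactly once. The next lemma cuts a formula into a shallow tree on top of small \emph{cells}. It combines the balancing step of Bonet and Buss~\cite{BB94} with a decomposition like the one in~\cite{Tal14}.

\begin{lemma}\label{lem:cut}
Let $F$ be a monotone formula, $0\le h<\C(F)$, $E=\lceil\C(F)-h\rceil$, and let $r\ge1$ be an integer. Then $F$ is equivalent to $T(\Phi_1,\dots,\Phi_K)$, where the $\Phi_v$ are monotone, $\C(\Phi_v)\le h$, and $T$ is a tree of depth at most $3\cdot2^rE$ with
\[
\log K\le\C(T)\le E+E/r+r+\log E+2.
\]
\end{lemma}

\begin{proof}
If $\C$ is depth, cut $F$ at distance $E$ from the root.

Otherwise, eliminate constants and split recursively every piece $Q$ with $S>2^h$ leaves, as follows. Find a subformula $H_0\circ H_1$ with more than $(1-2^{-r})S$ leaves such that each of $H_0,H_1$ has at most $(1-2^{-r})S$ leaves. Let $Q_0$ and $Q_1$ be obtained by replacing it with $0$ and $1$, respectively, and eliminating constants. By monotonicity,
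\[
Q=Q_0\lor(Q_1\land(H_0\circ H_1)).
\]
Each of the four new pieces has at most $(1-2^{-r})S$ leaves, so there are at most $2^rE$ levels of recursion. Each level adds three to the depth.

A leaf is duplicated only when it enters $Q_0$ and $Q_1$, which have fewer than $2^{-r}S$ variable leaves. Hence, at any level, a leaf of $F$ has at most $2^{E/r}$ copies in pieces of size above $2^h$. So each level splits at most $2^{E+E/r}$ pieces, and $K\le1+3\cdot2^rE\cdot2^{E+E/r}$.
\end{proof}

\subsection{Hard Distributions}

A pair of distributions $(\mu^1,\mu^0)$ on $\{0,1\}^N$ is \emph{$(h,\delta)$-hard} if $\mu^1(\phi)-\mu^0(\phi)\le\delta$ for every monotone formula $\phi$ with $\C(\phi)\le h$. A \emph{pair for} a possibly partial function $G$ is one in which $\mu^1$ is supported on $G^{-1}(1)$ and $\mu^0$ on $G^{-1}(0)$. All partial functions below are non-constant and can be computed by monotone formulas.

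\begin{lemma}\label{lem:hardcore}
There is a constant $\alpha_0$ such that, for $0<\delta\le1/2$, every $G$ of $N$ variables has an $(\mC(G)-\alpha_0\log(N/\delta),\,\delta)$-hard pair.
\end{lemma}

\begin{proof}
Suppose not. By the minimax theorem, some distribution on monotone formulas of the stated complexity satisfies $\E_\phi[\phi(x)-\phi(y)]>\delta$ for all $x\in G^{-1}(1)$ and $y\in G^{-1}(0)$. By Hoeffding's inequality, a threshold of $O(N/\delta^2)$ samples then computes $G$. Threshold functions have monotone formulas of logarithmic depth~\cite{Val84}. For large $\alpha_0$, this gives a formula for $G$ of complexity below $\mC(G)$.
\end{proof}

Theorem~\ref{thm:outer} needs a much smaller $\delta$, which parities of random functions provide.

\begin{lemma}\label{lem:xor}
There is a constant $\alpha_1$ such that, for all $k\ge2$ and all large enough $\ell$, some $g=g_1(x_1)\oplus\dots\oplus g_k(x_k)$ with $g_j\in\B_\ell$ has the following property. Let $\nu_\beta$ be uniform on $g^{-1}(\beta)$. Then every formula $\phi$ with $\C(\phi)\le\ell-\log\ell-\alpha_1$ satisfies $|\nu_1(\phi)-\nu_0(\phi)|\le2^{3-k}$.
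\end{lemma}

\begin{proof}
Choose the $g_j$ independently at random. For a fixed $\phi$, the correlation $Z=\E_x(-1)^{\phi(x)+g(x)}$ is a polynomial of degree $k$ in the independent signs $(-1)^{g_j(x_j)}$, and $\|Z\|_2=2^{-k\ell/2}$. Hypercontractivity~\cite[Theorem~9.21]{OD14} gives $\|Z\|_q\le(q-1)^{k/2}\|Z\|_2$ for $q\ge2$. For $q=2^\ell/16$ we get $\|Z\|_q\le4^{-k}$, and so $\Pr[|Z|>2^{-k}]\le2^{-kq}$.

There are $2^{O(Sk\ell)}$ formulas with at most $S$ leaves. Hence, if $\alpha_1$ is large enough, some $g$ has correlation at most $2^{-k}$ in absolute value with all formulas in question, including constants. It follows that $|\mathrm{Cov}(\phi,(-1)^g)|\le2^{1-k}$. This covariance equals $2\rho(1-\rho)(\nu_0(\phi)-\nu_1(\phi))$, where $\rho=\Pr[g=1]$ and $\rho(1-\rho)\ge3/16$.
\end{proof}

\subsection{Karchmer--Wigderson Games}

Every node of a protocol has a rectangle of inputs that reach it; we remove the nodes whose rectangles are empty. Turn Alice's nodes into $\lor$ gates and Bob's nodes into $\land$ gates. If an assignment satisfies all leaves whose rectangles contain a given input of Alice, then, by induction, it satisfies the root. Dually, if it falsifies all leaves whose rectangles contain a given input of Bob, then it falsifies the root~\cite{KW90}.

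We also use \emph{bisection}. Suppose that each player has a list of at most $R$ integers of absolute value at most $R$, and Alice's sum is larger. By exchanging sums of halves, they find a position where Alice's entry is larger, using $O(\log^2R)$ bits.

The following notion covers both strong and monotone composition. Their close relation was noted in~\cite{RMNPR24,Meir25}.

\begin{definition}
Let $f'$ be a partial function of $M$ variables, and let $G_1,\dots,G_M$ be partial functions of $N$ variables. A monotone formula $F$ on $M\times N$ matrices \emph{composes} $f'$ with $G_1,\dots,G_M$ if
\begin{itemize}
\item[(A)] $F(X)=1$ whenever, for some $a\in f'^{-1}(1)$, we have $G_i(X_i)=1$ for all $i\in a$;
\item[(B)] $F(Y)=0$ whenever, for some $b\in f'^{-1}(0)$, we have $G_i(Y_i)=0$ for all $i\notin b$.
\end{itemize}
\end{definition}

For monotone $f$ and $g$, any monotone formula for $f\diamond g$ composes $f$ with $g,\dots,g$.

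For arbitrary $f\in\B_m$ and $g\in\B_n$, we use the encoding $\hat x$ of a string $x$, whose coordinate $(j,\xi)$ is $1$ if and only if $x_j=\xi$. Monotone formulas in $\hat x$ are exactly de Morgan formulas in $x$. Define partial functions $f'(\hat a)=f(a)$ and
\[
G_{(i,\beta)}(\hat x)=[g(x)=\beta]\qquad(i\in[m],\ \beta\in\{0,1\}).
\]
Then $M=2m$, $N=2n$, $\mC(f')=\C(f)$, and $\mC(G_{(i,\beta)})=\C(g)$.

\begin{lemma}\label{lem:strong}
Some formula $F$ with $\C(F)=\C(\KW_f\circledast\KW_g)$ composes $f'$ with the functions $G_{(i,\beta)}$.
\end{lemma}

\begin{proof}
Take an optimal protocol and a leaf with answer $(i,j)$. There are bits $\beta,\xi$ such that, on the rectangle of this leaf,
\[
g(X_i)=\beta,\quad X_{i,j}=\xi,\quad g(Y_i)=1-\beta,\quad Y_{i,j}=1-\xi .
\]
Label the leaf with the variable in row $(i,\beta)$ and column $(j,\xi)$.

Consider an assignment as in (A), for some $a\in f^{-1}(1)$. Its row $(i,a_i)$ is $\hat X_i$ for some $X_i$ with $g(X_i)=a_i$. These $X_i$ form an input $X$ of Alice, and every leaf whose rectangle contains $X$ is satisfied. Similarly, in an assignment as in (B), row $(i,1-b_i)$ is $\hat Y_i$ with $g(Y_i)=b_i$, and every leaf whose rectangle contains $Y$ is falsified.
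\end{proof}

A protocol for the strong composition also solves $\KW_{f\diamond g}$. Moreover, substitutions turn $f\diamond g$ into $f$, and into $g$ or its negation. So, in both settings, an optimal $F$ satisfies
\begin{equation}\label{eq:trivial}
\C(F)\ge\mC(f')\qquad\text{and}\qquad\C(F)\ge\mC(G_i)\ \text{ for all }i.
\end{equation}

\subsection{Conductance}

Let $T$ be a tree with $K$ leaves, and let $c\in\mathbb R^K$ be positive. The \emph{conductance} $\cond_u(c)$ of a leaf $u$ is $c_u$. At an $\lor$ gate the conductances of the children add up, and at an $\land$ gate their reciprocals add up. The \emph{value} $\val_u(c)$ is defined in the same way, with maximum at $\lor$ gates and minimum at $\land$ gates. We omit the subscript at the root.

We have $\val(c)\ge\tau$ if and only if $T$ accepts the set $\{v:c_v\ge\tau\}$. Induction on the tree gives
\begin{equation}\label{eq:condval}
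\val(c)/K\le\cond(c)\le K\val(c).
\end{equation}

Fix a positive \emph{base} vector $c^0$. For a positive vector $z$, put
\[
s_u(z)=\ln\frac{\cond_u(c^0_1z_1,\dots,c^0_Kz_K)}{\cond_u(c^0)} .
\]
Define the means
\[
\langle s,s'\rangle_{\sigma,\theta}=\sigma\ln\big((1-\theta)e^{\sigma s}+\theta e^{\sigma s'}\big)\qquad(\sigma=\pm1,\ 0\le\theta\le1).
\]
They are monotone and commute with adding a constant to both arguments. At a leaf, $s_v=\ln z_v$. At a gate $u$ with children $u0$ and $u1$,
\begin{equation}\label{eq:gate}
s_u=\langle s_{u0},s_{u1}\rangle_{\sigma_u,\theta_u},
\end{equation}
where $\sigma_u=1$ for $\lor$, $\sigma_u=-1$ for $\land$, and $\theta_u\in(0,1)$ depends only on $c^0$.

\begin{definition}\label{def:stable}
Let $h\ge0$ and $0<p\le1/2$. A pair $(\mu^1,\mu^0)$ is \emph{$(h,t,p,\varepsilon)$-stable} if the following holds for every tree of depth at most $t$ and every base. Give each leaf $v$ a distribution $\mathcal D_v$ on monotone formulas of complexity at most $h$, and put
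\[
z_v(x)=p+(1-p)\E_{\phi\sim\mathcal D_v}\phi(x).
\]
Then $\E_{x\sim\mu^1}s(z(x))\le\E_{x\sim\mu^0}s(z(x))+\varepsilon$.
\end{definition}

\section{Proof of the Main Results}

\subsection{Proof Overview}

Let $F$ compose $f'$ with $G_1,\dots,G_M$. Cut it into a tree $T$ and cells that are slightly too small to compute any $G_i$. Then $\C(T)\approx\C(F)-\mC(G_i)$, so it suffices to build a formula for $f'$ of complexity about $\C(T)$.

Fix a matrix $Y$ whose rows are zeros of the respective functions $G_i$. The function $a\mapsto F(Y^a)$ computes $f'$. We approximate each cell $\Phi(Y^a)$ from below by a narrow DNF, which asks whether overwriting a \emph{few} rows of $a$ already satisfies the cell. An approximation from below still rejects the zeros of $f'$. The difficulty is to show that it accepts the ones.

Fix $a\in f'^{-1}(1)$ and start from a matrix $X$ whose rows in $a$ are ones of the $G_i$, so that $F(X)=1$. As the conductance of a cell, take its probability of accepting after each row of $a$ is overwritten with probability $p$. The conductance of $T$ is initially at least $1/K$. Now replace the rows of $X$ by those of $Y$, one at a time. One row changes the conductance of a cell by a factor of at most $1/p$. A priori, the conductance of $T$ could drop by this factor at each step. Stability says that it drops only by a constant factor, on average.

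At the end, $T$ is satisfied by cells that accept with probability $2^{-O(M)}$. For $p=M^{-\Omega(1)}$, each such cell needs only $O(M/\log M)$ overwritten rows, as desired.

It remains to show that hard pairs are stable, although $T$ itself may be large enough to compute $G_i$. We prove this in two ways. Lemma~\ref{lem:analytic} approximates the log-conductance by a polynomial of low degree, and it suffices for both theorems on strong composition. The polynomial has negative coefficients, so for monotone formulas we need Lemma~\ref{lem:monotone}, which uses a short protocol instead.

\subsection{Proof}

We first show how stability gives a formula for the outer function.

\begin{lemma}\label{lem:transfer}
Let $M\ge2$, and let $F=T(\Phi_1,\dots,\Phi_K)$ compose $f'$ with $G_1,\dots,G_M$, where $T$ has depth at most $t$ and the $\Phi_v$ are monotone with $\C(\Phi_v)\le h$. Suppose that every $G_i$ has an $(h,t,p,\varepsilon)$-stable pair $(\mu_i^1,\mu_i^0)$. If $d$ satisfies
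\[
\Pr[\mathrm{Bin}(M,p)>d]<\kappa:=\frac{e^{-2M\varepsilon}}{4K^4},
\]
then $\mC(f')\le\C(T)+\log\binom{M}{\le d}+O(\log M)$.
\end{lemma}

\begin{proof}
Let $Y$ have independent rows $Y_i\sim\mu_i^0$. Define
\[
\Psi_v(a)=\bigvee_{\substack{I\subseteq[M],\ |I|\le d\\ \Phi_v(Y^I)=1}}\ \bigwedge_{i\in I}a_i,
\qquad F_Y=T(\Psi_1,\dots,\Psi_K).
\]
For $b\in f'^{-1}(0)$, monotonicity gives $\Psi_v(b)\le\Phi_v(Y^b)$. Hence $F_Y(b)\le F(Y^b)=0$ by (B). We show that $\Pr_Y[F_Y(a)=1]\ge1/2$ for every $a\in f'^{-1}(1)$. By the union bound, some disjunction of $M+1$ formulas $F_Y$ then computes $f'$, which proves the lemma.

Fix $a\in f'^{-1}(1)$. Let $I\subseteq a$ contain each element of $a$ independently with probability $p$, and put
\[
c_v(X)=\kappa+\Pr_I[\Phi_v(X^I)=1].
\]

\emph{One row.} Fix $i\in a$ and all rows of $X$ except $X_i=x$. Put $J=I\setminus\{i\}$, and let $\phi_{v,J}(x)=\Phi_v(X^J)$. This is a monotone formula in $x$ of complexity at most $h$. Write $\mathbf 1$ for the all-ones row, and take the base $c_v^0=\kappa+\E_J\phi_{v,J}(\mathbf1)$. Then
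\[
c_v(X)=p\,c_v^0+(1-p)\big(\kappa+\E_J\phi_{v,J}(x)\big).
\]
Let $\mathcal D_v$ give weight $\kappa/c_v^0$ to the constant $1$, and weight $\Pr[J]\,\phi_{v,J}(\mathbf1)/c_v^0$ to $\phi_{v,J}$. These weights sum to one. A formula with $\phi_{v,J}(\mathbf1)=0$ vanishes identically, so $c_v(X)=c_v^0z_v(x)$ with $z_v$ as in Definition~\ref{def:stable}. By stability, changing the distribution of $x$ from $\mu_i^1$ to $\mu_i^0$ decreases $\E\ln\cond(c(X))$ by at most $\varepsilon$.

\emph{All rows.} Draw the rows of $X$ independently, from $\mu_i^1$ for $i\in a$ and from $\mu_i^0$ otherwise. By (A), $F(X)=1$. Since $c_v(X)\ge\Phi_v(X)$, we have $\val(c(X))\ge1$, and so $\cond(c(X))\ge1/K$ by~\eqref{eq:condval}. Changing the rows in $a$ one at a time yields
\[
\E_Y\ln\cond(c(Y))\ge-\ln K-M\varepsilon.
\]
As $c_v\le2$, the variable $\ln(2K)-\ln\cond(c(Y))$ is nonnegative. Its mean is at most $\ln(2K^2)+M\varepsilon$. By Markov's inequality, with probability at least $1/2$,
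\[
\cond(c(Y))\ge\frac{2K}{(2K^2e^{M\varepsilon})^2}=2K\kappa .
\]
In this case $\val(c(Y))\ge2\kappa$, so $T$ accepts the set of all $v$ with $\Pr_I[\Phi_v(Y^I)=1]\ge\kappa$. Since $\Pr[|I|>d]<\kappa$, each such $v$ has a set $I\subseteq a$ with $|I|\le d$ and $\Phi_v(Y^I)=1$. Thus $\Psi_v(a)=1$ for these $v$, and $F_Y(a)=1$.
\end{proof}

The first stability lemma assumes hardness in both directions.

\begin{lemma}\label{lem:analytic}
Let $0<\varepsilon\le1$, $\Delta=\lceil p^{-1}\ln(4\pi/(p\varepsilon))\rceil$, and $\delta=\frac{\varepsilon}{2}(t+2)^{-\Delta}$. If both $(\mu^1,\mu^0)$ and $(\mu^0,\mu^1)$ are $(h+\log\Delta+1,\delta)$-hard, then $(\mu^1,\mu^0)$ is $(h,t,p,\varepsilon)$-stable.
\end{lemma}

\begin{proof}
Regard each $s_u$ as a function of the complex variables $w_v=1-z_v$. If all $|w_v|<1$, then all $z_v$ lie in the open right half-plane. This half-plane is closed under sums, reciprocals, and positive multiples. Hence $s_u$ is holomorphic on the open unit polydisc, $s_u(0)=0$, and $|\mathrm{Im}\,s_u|\le\pi/2$. Let $s=\sum_{j\ge1}s^{(j)}$ be the expansion at the root into homogeneous polynomials.

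\emph{The tail is small.} Suppose that $H(\zeta)=\sum_jH_j\zeta^j$ is holomorphic on the unit disc and $|\mathrm{Im}\,H|\le\pi/2$. For $j\ge1$ and $0<\rho<1$,
\[
H_j\rho^j=\frac{\mathrm i}{\pi}\int_0^{2\pi}\mathrm{Im}\,H(\rho e^{\mathrm i\varphi})\,e^{-\mathrm ij\varphi}\,d\varphi,
\]
so $|H_j|\le\pi$. For $w\in[0,1-p]^K$, apply this to $H(\zeta)=s(\zeta w/(1-p))$. We get $|s^{(j)}(w)|\le\pi(1-p)^j$. Therefore the terms of degree above $\Delta$ contribute at most $\pi e^{-p\Delta}/p\le\varepsilon/4$ in absolute value.

\emph{The coefficients are small.} For a power series, put $\|\sum_\alpha H_\alpha w^\alpha\|=\sum_\alpha|H_\alpha|(t+2)^{-|\alpha|}$. This norm is submultiplicative. We claim that a node $u$ of height at most $j\le t$ satisfies
\[
\|s_u\|\le-\ln\Big(1-\frac1{t+2-j}\Big).
\]
For a leaf, $s_v=\ln(1-w_v)$ and the claim holds. For a gate, the claim for each child $u'$ gives $\|e^{\pm s_{u'}}-1\|\le e^{\|s_{u'}\|}-1\le1/(t+2-j)$. Now use~\eqref{eq:gate} and the series for the logarithm. Thus $\|s\|\le\ln2$, and the absolute values of the coefficients of degree at most $\Delta$ sum to at most $(t+2)^\Delta$.

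\emph{Monomials do not distinguish.} For $j\le\Delta$ and independent $\phi_i\sim\mathcal D_{v_i}$,
\[
w_{v_1}(x)\cdots w_{v_j}(x)=(1-p)^j\,\E\big[1-(\phi_1\lor\dots\lor\phi_j)(x)\big].
\]
The disjunction has complexity at most $h+\log\Delta+1$. So the means of this monomial under $\mu^1$ and $\mu^0$ differ by at most $\delta$. Altogether, the means of $s$ differ by at most $(t+2)^\Delta\delta+2\cdot\varepsilon/4=\varepsilon$.
\end{proof}

The second stability lemma assumes hardness in one direction only. What matters is that $q$ is sublinear in $t$. The change of variable $\chi$ in its proof is modeled on the comparison principle for quadratic backward stochastic equations~\cite{Kob00}; no result from that theory is needed.

\begin{lemma}\label{lem:monotone}
There is a constant $\alpha_2$ such that the following holds for $t\ge256$ and $q=\alpha_2t^{3/4}p^{-2}\log^3(t/p)$. Every $(h+q,p/2)$-hard pair is $(h,t,p,1)$-stable.
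\end{lemma}

\begin{proof}
Fix a tree, a base, and distributions $\mathcal D_v$. Write $s_u(x)$ for $s_u(z(x))$, so that $s_u(x)\in[\ln p,0]$. We may assume that all leaves have depth exactly $t$: replacing a leaf by an $\lor$ of two copies does not change any $s_u$.

We construct a protocol of depth $q$ for inputs $x,y$ with $s(x)\ge s(y)+1/2$, apart from a small set of bad inputs. It finds a monotone formula $\phi$ of complexity at most $h$ with $\phi(x)=1$ and $\phi(y)=0$. The players descend the tree while increasing
\[
\score(u)=\chi(s_u(x))-s_u(y)+\frac{\depth(u)}{8t},\qquad\text{where }\chi(s)=s+\frac{e^{2s}}8 .
\]
The score is at least $1/2$ at the root and never exceeds $\ln(1/p)+1/4$.

\medskip\noindent\emph{Step 1: convexity.}
For $\sigma=\pm1$, define $H$ by $H(\sigma e^{\sigma s})=\sigma e^{\sigma\chi(s)}$. For $s\in[\ln p,0]$, we have $1\le\chi'\le5/4$ and
\[
H''(\sigma e^{\sigma s})=\big(\chi''+\sigma\chi'(\chi'-1)\big)e^{\sigma(\chi-2s)}\ge\tfrac3{16}p^2e^{\sigma(\chi-2s)} .
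\]
We draw two consequences.

First, for a gate $u$ and $\theta\in[0,1]$, put $s_{u,\theta}=\langle s_{u0},s_{u1}\rangle_{\sigma_u,\theta}$. Convexity of $H$ gives $\chi(s_{u,\theta})\le\langle\chi(s_{u0}),\chi(s_{u1})\rangle_{\sigma_u,\theta}$. Since the means are monotone and commute with shifts,
\begin{equation}\label{eq:child}
\chi(s_{u,\theta}(x))-s_{u,\theta}(y)\le\max_{u'\in\{u0,u1\}}\big(\chi(s_{u'}(x))-s_{u'}(y)\big).
\end{equation}
Taking $\theta=\theta_u$, we see that some child of $u$ has score at least $\score(u)+1/(8t)$.

Second, let $S_0\in[\ln p,0]$, and let $S\in[\ln p,0]$ be a random variable with $|S-S_0|\le1$ and $\E e^{\sigma S}=e^{\sigma S_0}$. Expand $H$ to second order at $\sigma e^{\sigma S_0}$ and divide by $e^{\sigma\chi(S_0)}$. The linear term has mean zero, so
\begin{equation}\label{eq:strict}
\E\,\sigma\big(e^{\sigma(\chi(S)-\chi(S_0))}-1\big)\ge\Omega(p^2)\cdot\E(\chi(S)-\chi(S_0))^2 .
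\end{equation}

\medskip\noindent\emph{Step 2: random walks.}
Let $\lambda=\lfloor t^{1/4}\rfloor$, $\eta=1/\lambda$, and $\gamma=\alpha p^2t^{-3/4}$. Here $\alpha\le1/4$ is a small constant chosen in Step~3; in particular, $\gamma\le\eta/4$.

A \emph{walk} from a node $u=u_0$ of depth at most $t-\lambda$ has $\lambda$ phases. In phase $i$, run a Brownian motion $\theta$ from $\theta_{u_{i-1}}$ until it hits $0$ or $1$, and let $u_i$ be the corresponding child of $u_{i-1}$. Put $\sigma_i=\sigma_{u_{i-1}}$. The walk does not depend on the inputs.

During phase $i$, let $S(x)=s_{u_{i-1},\theta}(x)$. By~\eqref{eq:gate}, this defines a continuous process along the whole walk. Within phase $i$, the process $e^{\sigma_iS(x)}$ is affine in $\theta$, and hence is a bounded martingale. Alice and Bob follow, respectively,
\[
A=\chi(S(x))-\chi(s_u(x))-\gamma\qquad\text{and}\qquad B=S(y)-s_u(y),
\]
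with two modifications. At the end of phase $\lambda$, we append to this phase a time interval in which $B$ is constant and $A$ rises continuously by $\lambda/(8t)$. Also, each process is frozen forever when it first hits $\pm\eta$. Let $A_i$ and $B_i$ be their values at the end of phase $i$, with $A_0=-\gamma$ and $B_0=0$. Note that $A$ does not depend on $y$, and $B$ does not depend on $x$.

Suppose that $A_i>B_i$. Consider the first moment at which either process is frozen, or the end of phase $i$ if that comes earlier. Let it belong to phase $j$. We claim that
\begin{equation}\label{eq:gain}
\text{some child of $u_{j-1}$ has score at least $\score(u)+\gamma$.}
\end{equation}
Indeed, $A_i>B_i$ means that by the end of phase $i$ the process $A$ has not hit $-\eta$ and $B$ has not hit $\eta$. So $A>B$ at the chosen moment, and freezing has not yet altered either process. If the moment lies in a Brownian part, \eqref{eq:gain} follows from~\eqref{eq:child}. If it lies in the appended interval, the child $u_\lambda$ works, because the depth term of its score has grown by $\lambda/(8t)$.

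\medskip\noindent\emph{Step 3: a monotone statistic.}
Define
\[
\omega_i(\xi)=e^{-2\eta i}\sigma_i(e^{\sigma_i\xi}-1)\quad(1\le i\le\lambda),\qquad\omega_{\lambda+1}=0,\qquad\psi_i=\omega_i-\omega_{i+1}.
\]
These functions depend only on the walk. On $[-\eta,\eta]$ we have $\omega_i'\ge e^{-2\eta i-\eta}\ge\omega_{i+1}'$, so $\psi_i$ is nondecreasing there. Also, $|\psi_i|=O(\eta)$. For $Z\in\{A,B\}$, put
\[
\Lambda(Z)=\sum_{i=1}^\lambda\psi_i(Z_i)=\omega_1(Z_0)+\sum_{i=1}^\lambda\big(\omega_i(Z_i)-\omega_i(Z_{i-1})\big).
\]
Then $|\Lambda(Z)|=O(1)$. Optional stopping in each phase gives $\E\Lambda(B)=0$.

For Alice, let $A_i^-$ be the value at the end of the Brownian part of phase $i$. Thus $A_i^-=A_i$ for $i<\lambda$. Apply optional stopping and~\eqref{eq:strict} in each phase, conditionally on the past. Since $\omega_i'\ge e^{-3}$ on $[-\eta,\eta]$ and $\omega_1(-\gamma)\ge-2\gamma$, we obtain
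\[
\E\Lambda(A)\ge-2\gamma+\Omega(p^2)\cdot\E\Big[\sum_{i=1}^\lambda(A_i^--A_{i-1})^2+(A_\lambda-A_\lambda^-)\Big].
\]
The bracket is $\Omega(t^{-3/4})$ on every walk:
\begin{itemize}
\item If $|A_\lambda^-|\ge\eta/2$, then $|A_\lambda^--A_0|\ge\eta/4$. By Cauchy--Schwarz, the sum of squares is at least $1/(16\lambda^3)$.
\item Otherwise, $A$ is not frozen and has room for the whole rise, since $\lambda/(8t)\le\eta/2$. Then $A_\lambda-A_\lambda^-=\lambda/(8t)$.
\end{itemize}
The implied constants do not depend on $\alpha$. So we can fix $\alpha$ such that $\E\Lambda(A)\ge\gamma$.

\medskip\noindent\emph{Step 4: the protocol.}
Sample $R$ independent walks from every node of depth at most $t-\lambda$. Sample $R$ independent formulas from every $\mathcal D_v$. Call an input of a player \emph{good} if both of the following hold:
\begin{itemize}
\item at every such node, the sample mean of this player's $\Lambda$ is within $\gamma/4$ of its expectation;
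\item at every leaf, the sample mean of $\phi$ on this input is within $p/10$ of its expectation.
\end{itemize}
There are fewer than $2^{t+1}$ nodes. By Hoeffding's inequality, for some $R=(t/p)^{O(1)}$, each input is bad with probability at most $p/4$. Fix samples for which the $\mu^1$-measure of Alice's bad inputs and the $\mu^0$-measure of Bob's bad inputs sum to at most $p/2$.

Let $x$ and $y$ be good, and let the current node $u$ have depth at most $t-\lambda$. The sample mean of $\Lambda(A)-\Lambda(B)$ is at least $\gamma/2$. Alice rounds each term $\psi_i(A_i)$ down, and Bob rounds each term $\psi_i(B_i)$ up, to a multiple of $\gamma/(8\lambda)$. Alice's total is still larger. By bisection, they find a sampled walk and an index $i$ with $\psi_i(A_i)>\psi_i(B_i)$, and hence $A_i>B_i$.

They exchange the numbers of the phases in which their processes freeze, and so learn the index $j$ in~\eqref{eq:gain}. They then exchange approximations of their values at the two children of $u_{j-1}$, and move to a child of score at least $\score(u)+\gamma/2$. This round costs $O(\log^2(t/p))$ bits. As the score is bounded, there are $O(\gamma^{-1}\log(1/p))$ rounds.

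Once fewer than $\lambda$ levels remain, the players descend one level at a time. By Step~1, they can do this without decreasing the score, using $O(\log(t/p))$ bits per level. They reach a leaf $v$ of score at least $1/2$. There $s_v(x)-s_v(y)\ge1/4$, so $z_v(x)-z_v(y)\ge p/4$, and thus $\E_{\phi\sim\mathcal D_v}[\phi(x)-\phi(y)]\ge p/4$. Since both inputs are good, more of the sampled formulas accept $x$ than $y$. A last bisection finds one with $\phi(x)=1$ and $\phi(y)=0$. For a suitable $\alpha_2$, the total communication is at most $q$.

\medskip\noindent\emph{Step 5: conclusion.}
Fix $\tau\in[\ln p,0]$. Run the protocol on the good $x$ with $s(x)\ge\tau+1/2$ and the good $y$ with $s(y)\le\tau$. It yields a monotone formula of complexity at most $h+q$ that accepts all these $x$ and rejects all these $y$. (If one of the two sets is empty, take a constant.) Hardness of the pair and the bound on bad inputs give
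\[
\Pr_{x\sim\mu^1}[s(x)\ge\tau+1/2]\le\Pr_{y\sim\mu^0}[s(y)>\tau]+p .
\]
Integrating over $\tau\in[\ln p,0]$, we get $\E_{\mu^1}s-\E_{\mu^0}s\le1/2+p\ln(1/p)<1$.
\end{proof}

It remains to choose the parameters.

\begin{proof}[Proof of Theorems~\ref{thm:strong} and~\ref{thm:monotone}]
For Theorem~\ref{thm:strong}, take $F$, $f'$, and the $G_i$ from Lemma~\ref{lem:strong}. For Theorem~\ref{thm:monotone}, let $F$ be an optimal monotone formula for $f\diamond g$, with $f'=f$ and $G_i=g$. In both cases $m\le M\le2m$, $N\le2n$, $\mC(f')\le2M$, and all $G_i$ have the same complexity $\Gamma=\mC(G_i)$. By~\eqref{eq:trivial}, we may assume that $M$ is large. Put
\[
p=M^{-1/100},\qquad r=\lfloor\tfrac1{10}\log M\rfloor,\qquad t=\lceil9M^{1.1}\rceil,\qquad h=\Gamma-\alpha_0\log(2N/p)-M^{0.9}.
\]
If $h<0$, we are done by~\eqref{eq:trivial}. We are also done if $\C(F)>\mC(f')+h$. So assume that neither holds. Then $0\le h<\C(F)$ and $E=\lceil\C(F)-h\rceil\le3M$.

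Lemma~\ref{lem:cut} gives a tree $T$ of depth at most $t$ with
\[
\log K\le\C(T)\le E+O(M/\log M).
\]
By Lemma~\ref{lem:hardcore}, every $G_i$ has an $(h+M^{0.9},p/2)$-hard pair. The parameter $q$ of Lemma~\ref{lem:monotone} is $O(M^{0.845}\log^3M)$, which is below $M^{0.9}$. So these pairs are $(h,t,p,1)$-stable.

Apply Lemma~\ref{lem:transfer} with $\varepsilon=1$. We have $\kappa=2^{-O(M)}$ and $\Pr[\mathrm{Bin}(M,p)>d]\le2^Mp^d$, so some $d=\Theta(M/\log M)$ suffices. Then $\log\binom M{\le d}\le d\log(eM/d)=O(M\log\log M/\log M)$. Therefore
\[
\mC(f')\le\C(F)-h+O\Big(\frac{M\log\log M}{\log M}\Big).
\]
Substituting the value of $h$ proves both theorems.
\end{proof}

For Theorem~\ref{thm:strong} alone, Lemma~\ref{lem:analytic} with $\varepsilon=1$ can replace Lemma~\ref{lem:monotone}. De Morgan formulas are closed under negation, so hardness holds in both directions, and the required $\delta$ has $\log(1/\delta)=O(M^{0.01}\log^2M)$.

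\begin{proof}[Proof of Theorem~\ref{thm:outer}]
Put
\[
M=2m,\qquad p=2^{-r}/M,\qquad\varepsilon=1/M,\qquad t=9M\cdot2^r,
\]
and take $\Delta$ and $\delta$ from Lemma~\ref{lem:analytic}. Let $k$ be the least integer with $2^{3-k}\le\delta$. Since $r\ge\log m$, both $\Delta$ and $k$ are $2^{O(r)}$. Take $g$ from Lemma~\ref{lem:xor}, and put
\[
h=\ell-\log\ell-\alpha_1-\log\Delta-1 .
\]
A formula for $g$ distinguishes $\nu_1$ from $\nu_0$ perfectly, so $\C(g)>\ell-\log\ell-\alpha_1>h$. On the other hand, DNFs for the $g_j$ under a formula for parity give
\[
\C(g)\le\ell+O(\log(k\ell))=h+O(r+\log\ell).
\]
It thus suffices to prove that $\C(F)\ge\C(f)+h-O(r)$, where $F$ is given by Lemma~\ref{lem:strong}.

As before, we may assume that $h\ge0$ and $\C(F)\le\C(f)+h$. Then $E=\lceil\C(F)-h\rceil\le\C(f)+1\le3M$. Since $\C(f)\le r^2$, Lemma~\ref{lem:cut} gives a tree $T$ of depth at most $t$ with
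\[
\log K\le\C(T)\le E+O(r).
\]
For row $(i,\beta)$, take the images of $\nu_\beta$ and $\nu_{1-\beta}$ under $x\mapsto\hat x$. By Lemmas~\ref{lem:xor} and~\ref{lem:analytic}, they form an $(h,t,p,\varepsilon)$-stable pair for $G_{(i,\beta)}$.

In Lemma~\ref{lem:transfer}, we now have $\log(1/\kappa)=O(\C(f)+r)$ and $\Pr[\mathrm{Bin}(M,p)>d]\le(Mp)^{d+1}=2^{-r(d+1)}$. So some $d=O(\C(f)/r+1)$ suffices, and
\[
\log\binom M{\le d}\le d\log(M+1)=O\Big(\frac{\C(f)\log m}{r}+\log m\Big)=O(r).
\]
Hence $\C(f)\le E+O(r)\le\C(F)-h+O(r)$, as required.
\end{proof}

\end{document}
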